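\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\newtheorem{Prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sS}{\mathcal S}
\newcommand{\sH}{\mathcal H}
\newcommand{\sO}{\mathcal O}
\newcommand{\sB}{\mathcal B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bq}{\boldsymbol q}
\newcommand{\bd}{\mathbf d}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\rA}{\mathsf A}
\newcommand{\rB}{\mathsf B}
\newcommand{\la}{\lambda}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\hs}{\mathrm{hs}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
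\DeclareMathOperator{\End}{End}

\begin{document}

\title[Quantum Schur superalgebras at roots of unity]{Quantum Schur superalgebras at roots of unity and Kazhdan--Lusztig polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the irreducible characters of the quantum Schur superalgebra $\sS(m|n,r)$, and the composition factors of its super-cell modules, for all $m,n,r$ and over every field. In quantum characteristic $e$, both are expressed through the decomposition numbers of the level one KLR algebra of a cyclic quiver with $e+2$ vertices. In characteristic zero these numbers are values of affine parabolic Kazhdan--Lusztig polynomials. We deduce a character formula for all finite dimensional irreducible representations of quantum $\mathfrak{gl}(m|n)$ at a root of unity, and a corresponding formula for $GL(m|n)$ in odd characteristic.
\end{abstract}

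\maketitle

\section{Introduction}

Kazhdan--Lusztig theory enters the representation theory of $q$-Schur algebras in two places. For a generic parameter, the cells of the symmetric group produce the irreducible modules. At a complex root of unity, the composition multiplicities of the cell modules are values of affine parabolic Kazhdan--Lusztig polynomials \cite{VV}. For the quantum Schur superalgebra $\sS(m|n,r)$, the first half of this picture is due to Du and Rui. They constructed a cellular basis over $\mathbb Q(\upsilon)$ and proved that the super-cell modules $L(\nu)$, indexed by the $(m,n)$-hook partitions of $r$, form a complete set of irreducible modules \cite[Prop.~7.4, Th.~7.5]{DR}. The present paper supplies the second half.

After specialization the irreducible modules have been classified. For $q=1$ this was done by Donkin \cite{D2} and Brundan--Kujawa \cite{BKu}. At roots of unity it was done by Du--Gu--Wang \cite{DGW} when $m+n\ge r$, and by Du--Lin--Zhou \cite{DLZ} for all $m,n,r$ in characteristic different from $2$. There can be more irreducible modules than super-cells, and a non-semisimple Schur superalgebra with $mn\ne0$ is not cellular \cite{MZ}. Much less is known about characters. Blocks of weight one are described for $q=1$ in \cite{HKN}. Giannelli and Lim \cite{GL} reduce the weight multiplicities for $q=1$ to those of Schur algebras together with the projective signed $p$-Kostka numbers. We know of no earlier general formula for the irreducible characters, or for the composition factors of $L(\nu)$, when $mn\neq0$.

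In this paper we give such formulas, with no restriction on $m,n,r$, the field or the root of unity. Let $e$ be the quantum characteristic. To a pair of partitions with $|\la|+e|\mu|=r$ we attach a partition $\kappa(\la,\mu)$ by adding two runners to the $e$-abacus of $\la$. Let $d_{\kappa,\kappa'}$ be the decomposition numbers of the level one KLR algebra with $e+2$ vertices. Theorem~\ref{main} states that the irreducible modules $D(\sigma,\tau)$ are governed by the unitriangular system
$$
\hs_\la(\xi/\eta)\,s_\mu(\eta_1^e,\dots,\eta_n^e)=\sum_{|\sigma|+e|\tau|=r}d_{\kappa(\la,\mu),\kappa(\sigma,\tau)}\ch D(\sigma,\tau),
$$
and that $[L(\nu):D(\sigma,\tau)]=d_{\kappa(\nu,\emptyset),\kappa(\sigma,\tau)}$. In characteristic zero the coefficients are values of Kazhdan--Lusztig polynomials. In positive characteristic no closed form is known for them, and we do not provide one. Already for $n=0$ they include all decomposition numbers of Schur algebras.

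Several ideas in the proof come from the non-super theory. Adding an empty or a full runner goes back to James--Mathas \cite{JM} and Fayers \cite{F}; see also \cite{CM}. Its counterpart for KLR algebras is the subdivision of an edge, due to Maksimau \cite{Ma}; see also \cite{Q}. Comparing Hecke-type and KLR-type algebras through polynomial representations is the method of \cite{Ro,SW,MS}. The new point is that two subdivisions with opposite orientations allow one KLR algebra to contain both the symmetrizers and the antisymmetrizers of the Hecke algebra.

The paper is arranged as follows. We recall KLR algebras in \S2. The abacus combinatorics is developed in \S3, and \S4 shows that certain words separate the modules we need. In \S5 we realize signed $q$-permutation modules by operators on power series, and in \S6 we map an idempotent truncation of the KLR algebra onto $\sS(m|n,r)$. The main theorem is proved in \S7 and applied to supergroups in \S8.

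\medskip
{\it The following notation is fixed throughout.}

Let $F$ be a field, $v\in F^\times$ and $q=v^2$. Let $e\ge2$ be minimal with $1+q+\dots+q^{e-1}=0$. We assume that $e$ exists, since otherwise the Hecke algebra is semisimple and the generic theory applies. Put $I=\mathbb Z/e\mathbb Z=\{0,\dots,e-1\}$. Let $\sO=F[[t]]$, with fraction field $K$, and regard $\sO$ as a $\mathbb Z[\upsilon,\upsilon^{-1}]$-algebra via $\upsilon\mapsto v+t$. Put
$$
\bq=(v+t)^2,\qquad [c]=\frac{\bq^c-1}{\bq-1},\qquad \theta(X,Y)=Y-\bq X-1 .
$$
Then $[c]\equiv[c']$ modulo $t$ if and only if $c\equiv c'$ modulo $e$. For $i,j\in I$, the element $\theta([i],[j])$ is a unit unless $j=i+1$ in $I$.

The character $\ch M$ of an $\sS(m|n,r)$-module is the generating polynomial of its weight multiplicities, in variables $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_n$. Leading monomials refer to the lexicographic order. We write $s_\mu$ for a Schur polynomial and $\hs_\la(\xi/\eta)=\sum_\sigma s_\sigma(\xi)s_{\la^t/\sigma^t}(\eta)$ for a hook Schur polynomial \cite{BR}.

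\section{KLR algebras and their Specht modules}

Let $J=I\cup\{a,b\}$ be the vertex set of the cyclic quiver
$$
0\to a\to b\to1\to2\to\dots\to e-1\to0 .
$$
We call the vertices {\it colours}, and identify $J$ with $\mathbb Z/(e+2)\mathbb Z$ in the displayed order. Put $\bar a=0$, $\bar b=1$, and $\bar i=i$ for $i\in I$. For distinct colours $i,j$ define
$$
p_{ij}(X,Y)=\begin{cases}
\theta(X,Y),&\text{if $(i,j)=(a,b)$, or $0\ne i\in I$ and $j=i+1\in I$,}\\
Y-X,&\text{if $(i,j)=(0,a)$ or $(1,b)$,}\\
1,&\text{otherwise.}
\end{cases}
$$
For a word $\bj=j_1\cdots j_N$ in the colours, let $\Pol_\bj=\sO[[X_1-[\bar j_1],\dots,X_N-[\bar j_N]]]$. Let $s_k$ interchange $X_k$ and $X_{k+1}$, and put $\partial_k=(X_k-X_{k+1})^{-1}(1-s_k)$. For $f\in\Pol_\bj$ set
$$
\psi_kf=\begin{cases}\partial_kf\in\Pol_\bj,&\text{if }j_k=j_{k+1},\\
p_{j_{k+1}j_k}(X_k,X_{k+1})\,s_kf\in\Pol_{s_k\bj},&\text{otherwise.}\end{cases}
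$$
Let $R$ be the algebra of operators on $\Pol=\bigoplus_\bj\Pol_\bj$ generated by the projections $1_\bj$, the multiplication operators and the $\psi_k1_\bj$. It is the direct sum of algebras $R_\gamma$, where $\gamma\in\mathbb N^J$ is the content of the words.

This is a completed KLR algebra in its polynomial representation \cite[\S3.2]{Ro}. Modulo $t$, substitute $X=[\bar j]+q^{\bar j}y$ on strands of colour $j$. Every $p_{ij}\ne1$ then becomes a nonzero multiple of $y-y'$. Hence $R/tR$ is the completion of the usual KLR algebra over $F$ of type $A^{(1)}_{e+1}$. By an {\it $R$-module} we mean a finite dimensional $R/tR$-module. All irreducible modules of $R_\gamma$ are of this kind.

Let $\fn$ be the positive part of $\widehat{\mathfrak{sl}}_{e+2}$ over $\mathbb Q$, with Chevalley generators $f_j$, $j\in J$. We use the following standard facts; see \cite[Th.~3.7]{Ro} and \cite[\S\S2--3]{KL}.

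\begin{itemize}
\item[(R1)] For any choice of reduced expressions, the elements $\psi_w1_\bj$ form a basis of $R1_\bj$ as a right $\Pol_\bj$-module.
\item[(R2)] An $R$-module $M$ defines a linear form $f_{j_1}\cdots f_{j_N}\mapsto\dim1_\bj M$ on $U(\fn)$. The forms of the irreducible modules are linearly independent.
\item[(R3)] Let $M$ be irreducible, and let $c$ be maximal such that some word of $M$ begins with $j^c$. The part of $M$ lying over such words is $L(j^c)\boxtimes M'$, where $L(j^c)$ is the irreducible nil-Hecke module and $M'$ is irreducible. The triple $(j,c,M')$ determines $M$.
\end{itemize}

Suppose $\bj$ is divided into segments of constant colour, called {\it runs}. The usual nil-Hecke idempotent $g\in1_\bj R1_\bj$ projects $\Pol_\bj$ onto the functions symmetric in each run. It has the form $\partial_{w_0}\circ f$, where $w_0$ reverses every run and $f\in\Pol_\bj$. The dimension of $gM$ is $\dim 1_\bj M$ divided by the factorials of the lengths of the runs.

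The level one cyclotomic quotient of $R/tR$ is cellular over every field; see \cite{HM} and \cite[Th.~A, C]{EM}. Its Specht modules $S^\kappa$ are indexed by partitions, and $\dim1_\bj S^\kappa$ is the number of standard $\kappa$-tableaux with colour sequence $\bj$. Here the node in row $x$ and column $y$ has colour $y-x$ modulo $e+2$. The irreducible modules $D^\kappa$ are indexed by the $(e+2)$-restricted partitions. The numbers
$$
d_{\kappa,\kappa'}=[S^\kappa:D^{\kappa'}]
$$
vanish unless $\kappa'\trianglelefteq\kappa$ and the two partitions have the same $(e+2)$-core. Moreover $d_{\kappa',\kappa'}=1$.

\begin{Lemma}\label{flat}
Let $\varrho$ be an $(e+2)$-core. There is an exact functor $M\mapsto M^\flat$ from modules for the level one quotient to $R$-modules with the following properties.
\begin{itemize}
\item[(1)] $\dim1_\bj(S^\kappa)^\flat$ is the number of standard tableaux of shape $\kappa/\varrho$ with colour sequence $\bj$.
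\item[(2)] The nonzero modules $(D^\kappa)^\flat$ are irreducible and pairwise non-isomorphic.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose cores $\emptyset=\varrho^0\subset\dots\subset\varrho^s=\varrho$ such that $\varrho^u$ arises from $\varrho^{u-1}$ by adding all its addable nodes of one colour $j_u$, say $c_u$ of them. Let $g$ be the nil-Hecke idempotent of $j_1^{c_1}\cdots j_s^{c_s}$, acting on the first $|\varrho|$ strands. Put $M^\flat=gM$, with $R$ acting on the remaining strands.

If the colour sequence of a standard tableau begins with $j_1^{c_1}\cdots j_u^{c_u}$, then the corresponding nodes fill $\varrho^u$. This gives (1). It also shows that no word of $D^\kappa$ begins with $j_1^{c_1}\cdots j_{u-1}^{c_{u-1}}j_u^{c_u+1}$. Applying (R3) $s$ times gives (2).
\end{proof}

\section{Signed words and the extended abacus}

For $d\in\mathbb N^I$, define the {\it even word} and the {\it odd word} of $d$ to be, respectively,
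\begin{equation}\label{words}
1^{d_1}2^{d_2}\cdots(e-1)^{d_{e-1}}0^{d_0}a^{d_0}b^{d_1},\qquad
0^{d_0}(e-1)^{d_{e-1}}\cdots1^{d_1}b^{d_1}a^{d_0}.
\end{equation}
When $|d|=1$ both equal one of $0a$, $1b$, $2,\dots,e-1$. We call these the {\it letters}, of residues $0,1,2,\dots,e-1$. Put $\delta=(1,\dots,1)\in\mathbb N^I$.

A {\it signed composition} $\alpha$ of $r$ is a composition whose parts are declared even or odd. Zero parts are ignored, and a part equal to $1$ may be given either parity. The set $\Lambda(m|n,r)$ of weights consists of the signed compositions with $m$ even parts followed by $n$ odd parts. We put $\omega=(1^r)$.

An {\it $\alpha$-type} is a sequence $\bd=(d^1,d^2,\dots)$ in $\mathbb N^I$ with $|d^u|=\alpha_u$. Its word $\bj(\bd)$ is the concatenation of the words of the $d^u$, taken even or odd according to the parity of $\alpha_u$. These pieces are the {\it blocks} of $\bj(\bd)$. Let $g_\bd$ be the nil-Hecke idempotent for the runs displayed in \eqref{words}.

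Call $\gamma\in\mathbb N^J$ {\it balanced} if $\gamma_a=\gamma_0$ and $\gamma_b=\gamma_1$. Call it {\it bad} if $\gamma_a>\gamma_0$ or $\gamma_b>\gamma_1$. A word is bad if one of its initial segments has bad content. An $R$-module is {\it admissible} if it is annihilated by $1_\bj$ for every bad word $\bj$.

We encode a partition $\la$ by beads at the positions $\la_j-j$, $j\ge1$. Adding a node of content $c$ moves a bead from $c-1$ to $c$. On the $e$-abacus, position $\ell e+i$ is level $\ell$ of runner $i\in I$. The {\it extended abacus} has the runners
$$
\rA,\ 0,\ \rB,\ 1,\ 2,\ \dots,\ e-1,
$$
and its level $\ell$ consists of the positions $\ell(e+2),\dots,\ell(e+2)+e+1$ in this order. Moves that enter these runners have the colours $0,a,b,1,2,\dots,e-1$, respectively.

\begin{Defn}\label{kappa}
Fix $r$ and put $k=r+2$. For partitions $\la,\mu$ with $|\la|+e|\mu|\le r$, let $\kappa(\la,\mu)$ be the partition with the following extended abacus.
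\begin{itemize}
\item The runners $0,\dots,e-1$ are those of the $e$-abacus of $\la$.
\item Runner $\rA$ has beads at the levels $\mu_j-j-k$, $j\ge1$.
\item Runner $\rB$ has beads at all levels less than $k$.
\end{itemize}
Let $\Pi_r$ be the set of pairs $(\la,\mu)$ with $|\la|+e|\mu|=r$.
\end{Defn}

The partition $\varrho=\kappa(\emptyset,\emptyset)$ is an $(e+2)$-core. From now on $\flat$ refers to this core.

\begin{Lemma}\label{block}
Let $(\la,\mu)\in\Pi_r$. Then $\kappa(\la,\mu)$ is $(e+2)$-restricted, and every composition factor of $S^{\kappa(\la,\mu)}$ is $D^{\kappa(\sigma,\tau)}$ for some $(\sigma,\tau)\in\Pi_r$.
\end{Lemma}

\begin{proof}
The largest bead lies on $\rB$, and $\rB$ is full below it. So there are at most $e+1$ consecutive gaps below this bead, which is the first assertion.

Let $\kappa'\trianglelefteq\kappa(\la,\mu)$ have the same core. It has no larger bead, so its runner $\rB$ is unchanged. Its runner $\rA$ encodes a partition $\tau$, and its other runners encode a partition $\sigma$ with the same $e$-core as $\la$. The $(e+2)$-weight of $\kappa'$ is the $e$-weight of $\sigma$ plus $|\tau|$. Hence $|\sigma|+e|\tau|=r$.
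\end{proof}

\begin{Prop}\label{chains}
Let $(\la,\mu)\in\Pi_r$ and $M=(S^{\kappa(\la,\mu)})^\flat$. Then $M$ is admissible. For an $\alpha$-type $\bd$, $\dim g_\bd M$ is the number of chains of pairs from $(\emptyset,\emptyset)$ to $(\la,\mu)$ whose $u$th step is as follows.
\begin{itemize}
\item[(1)] If $\alpha_u$ is even, the first partition gains a horizontal strip of residue content $d^u$, and the second is unchanged.
\item[(2)] If $\alpha_u$ is odd, then for some $c\ge0$ the second partition gains a horizontal strip of size $c$, and the first gains a vertical strip of residue content $d^u-c\delta$.
\end{itemize}
\end{Prop}

\begin{proof}
The nodes of $\kappa(\la,\mu)/\varrho$ are moves in two ranges of positions. The upper range, near level $0$, accounts for $\la$. The lower range, near level $-k$, accounts for $\mu$. By the choice of $k$ the ranges are disjoint. In $\varrho$, runner $\rA$ is empty and runner $\rB$ is full throughout the upper range, and all runners except $\rA$ are full throughout the lower range.

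Consider any stage of a standard tableau. Let $c_j$ and $c_j'$ count the moves of colour $j$ made so far in the upper and the lower range. A bead can only leave an occupied position and enter an empty one. Therefore
$$
c_a\le c_0,\qquad c_b\le c_1,\qquad c'_a\le c'_b\le c'_1\le\dots\le c'_{e-1}\le c'_0 .
$$
Thus no bad word occurs. At a stage of balanced content all these inequalities are equalities, so the shape reached has the form $\kappa(\la',\mu')$.

It remains to decide when one block leads from $\kappa(\la',\mu')$ to $\kappa(\la'',\mu'')$. Each colour occurs in a single run. So no move is used twice, and the two shapes determine the shapes between the runs. The only further condition concerns a position that is both entered and left: it must be entered first if it is initially empty, and left first otherwise. By \eqref{words}, an even word enters each runner other than $\rB$ before leaving it, and leaves $\rB$ before entering it. An odd word leaves each runner other than $\rA$ before entering it, and enters $\rA$ before leaving it.

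In the upper range the conditions on $\rA$ and $\rB$ hold for both words. On the other runners they say that nodes of $\la''/\la'$ with consecutive contents lie in one row (even word) or in one column (odd word).

In the lower range, a node of $\mu''/\mu'$ uses every colour once and passes through all the full runners. This is impossible for an even word. For an odd word only the condition on $\rA$ remains, and it says that $\mu''/\mu'$ is a horizontal strip.
\end{proof}

For an $R$-module $M$, let $\ch_{m|n}M$ be the polynomial in $\xi,\eta$ whose coefficient at $\alpha\in\Lambda(m|n,r)$ is $\sum_\bd\dim g_\bd M$, summed over all $\alpha$-types. The proposition and Pieri's rules give
\begin{equation}\label{stand}
\ch_{m|n}(S^{\kappa(\la,\mu)})^\flat=\hs_\la(\xi/\eta)\,s_\mu(\eta_1^e,\dots,\eta_n^e).
\end{equation}

\section{Separating admissible modules}

\begin{Prop}\label{separate}
Let $\gamma$ be balanced with $\sum_{i\in I}\gamma_i=r$, and let $N\ge r$. The class of an admissible $R_\gamma$-module $M$ in the Grothendieck group is determined by the numbers $\dim g_\bd M$, where $\bd$ runs over the $\alpha$-types for all $\alpha\in\Lambda(N|N,r)$.
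\end{Prop}

\begin{proof}
Let $U^0$ be the sum of the balanced weight spaces of $U(\fn)$. The monomials of the bad words of balanced content span a two-sided ideal $\sB$ of $U^0$. Let $f_\bd$ be the monomial of $\bj(\bd)$, with a divided power for each run. The linear form of $M$ vanishes on $\sB$ and takes the value $\dim g_\bd M$ at $f_\bd$. By (R2) it suffices to show that the $f_\bd$ span $U^0_\gamma$ modulo $\sB$.

Take a PBW basis in which the root vectors of bad weight come first. A basis monomial of balanced weight either begins with such a vector, and so lies in $\sB$, or has only balanced factors. Thus $U^0=U(\fn^0)+\sB$, where $\fn^0$ is the balanced part of $\fn$.

Realize $\fn$ in $\mathfrak{sl}_{e+2}(\mathbb Q[u])$, with rows and columns labelled by the runners:
$$
f_0=uE_{e-1,\rA},\quad f_a=E_{\rA,0},\quad f_b=E_{0,\rB},\quad f_1=E_{\rB,1},\quad f_i=E_{i-1,i}\ \ (2\le i<e).
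$$
A root vector $u^cE_{x,x'}$ with $x\ne x'$ is balanced exactly when $x,x'\in I$. Hence
$$
\fn^0=\fn'\oplus\bigoplus_{c\ge1}\fz_c .
$$
Here $\fn'$ is the positive part of $\widehat{\mathfrak{sl}}_e$, supported on $I\times I$. The space $\fz_c$ is two dimensional and central in $\fn^0$; it consists of $u^c$ times the traceless diagonal matrices that are scalar on $I$. The algebra $\fn'$ is generated by $[f_0,f_a]$, $[f_1,f_b]$, $f_2,\dots,f_{e-1}$. Modulo $\sB$ these generators are the monomials of the letters.

Grade $U(\fn^0)$ by giving $\fn'$ degree $0$ and $\fz_c$ degree $c$. For $1\le c\le r$, choose $h_c,h_c'\in U(\fn^0)$ of the correct weight that are congruent modulo $\sB$ to the divided power monomials of the even and the odd word of $c\delta$. They have degree at most $c$, and by weight considerations their components of degree $c$ are polynomials in $\fz_1,\dots,\fz_c$. Let $\ell_c,\ell'_c\in\fz_c$ be the linear terms of these polynomials. We claim that $\ell_c,\ell_c'$ form a basis of $\fz_c$.

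Let $\fn$ act on the right on row vectors. Take the $r$-fold tensor power, with independent variables $u_1,\dots,u_r$, and in it the vector $v_\rB^{\otimes r}$. An element of bad weight kills this vector, because the image would have more than $r$ factors $v_\rB$ or a negative number of factors $v_\rA$. An element of balanced weight multiplies it by a polynomial. This gives a homomorphism
$$
\varepsilon:U^0/\sB\longrightarrow\mathbb Q[u_1,\dots,u_r].
$$
It kills $\fn'$ and sends $\fz_c$ to multiples of the $c$th power sum. Also $\varepsilon(h_c')=0$, while $\varepsilon(h_c)$ is the $c$th elementary symmetric polynomial. The first $r$ power sums are algebraically independent, and the $c$th elementary symmetric polynomial involves the $c$th power sum. Hence $\varepsilon(\ell_c)\ne0=\varepsilon(\ell'_c)$. The symmetry $a\leftrightarrow b$, $i\leftrightarrow1-i$ of the diagram preserves $\sB$ and interchanges even and odd words. It yields a second homomorphism $\varepsilon'$ with $\varepsilon'(\ell_c')\neq0=\varepsilon'(\ell_c)$. The claim follows.

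Consequently the top components of the $h_c,h_c'$ generate the polynomial algebra on $\fz_1,\dots,\fz_r$. By induction on the degree, $U(\fn^0)_\gamma$ is spanned by products
$$
h_{c_1}\cdots h_{c_s}\;x\;h'_{c'_1}\cdots h'_{c'_{s'}},
$$
where $x$ is a monomial in the generators of $\fn'$. Modulo $\sB$ such a product is an element $f_\bd$ with at most $r$ blocks, in which the even blocks precede the odd ones.
\end{proof}

\section{Signed $q$-permutation modules and power series}

Let $\sH$ be the Hecke algebra of $\fS_r$ over $\sO$, with $(T_k-\bq)(T_k+1)=0$. For a signed composition $\alpha$, let $\fS_\alpha$ be its Young subgroup. Let $z_\alpha$ be the product, over the factors of $\fS_\alpha$, of $\sum_wT_w$ for an even part and $\sum_w(-\bq)^{-l(w)}T_w$ for an odd part.

The quantum Schur superalgebra is defined over $\mathbb Z[\upsilon,\upsilon^{-1}]$, and we write $\sS_\sO$, $\sS_K$, $\sS_F$ for its base changes. Thus $\sS_F=\sS_\sO/t\sS_\sO$ for every $q$, including $q=-1$. Since $\bq+1$ is not a zero divisor in $\sO$, \cite[Th.~5.8]{DR} gives
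$$
\sS_\sO(m|n,r)=\End_\sH\Big(\bigoplus_{\alpha\in\Lambda(m|n,r)}z_\alpha\sH\Big).
$$
This algebra has a basis $\{\phi_A\}$, indexed by the $(m+n)\times(m+n)$ matrices over $\mathbb N$ with entry sum $r$ whose two off-diagonal blocks have entries in $\{0,1\}$. We multiply by composition. The signed product of \cite{DR} gives an isomorphic algebra, by changing the signs of some $\phi_A$. The $\mathbb Z_2$-grading comes from the parity of the weights and plays no further role.

Suppose $\beta$ refines $\alpha$, with inherited parities. We then have the {\it inclusion} $z_\alpha\sH\subseteq z_\beta\sH$ and the {\it projection} $z_\beta\sH\to z_\alpha\sH$, $z_\beta\mapsto z_\alpha$.

Let $A$ have row sums $\alpha$ and column sums $\beta$. Let $\alpha'$ and $\beta'$ list its entries by rows and by columns, and let $w_A$ be the shortest element of its double coset. The definition of $\phi_A$ in \cite[\S5]{DR} says that it is the composite
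\begin{equation}\label{factor}
z_\beta\sH\subseteq z_{\beta'}\sH\xrightarrow{\ T_{w_A}\cdot\ }z_{\alpha'}\sH\longrightarrow z_\alpha\sH .
\end{equation}

\begin{Lemma}\label{generate}
Every $\phi_A$ is an $\sO$-linear combination of composites of inclusions and projections.
\end{Lemma}

\begin{proof}
The middle map in \eqref{factor} is a composite of maps that swap two adjacent parts. The entries $a_{ij}$ and $a_{i'j'}$ are swapped only if $i<i'$ and $j>j'$. If both exceed $1$, they lie in the same diagonal block of $A$. So in every swap the two parts can be given the same parity.

Consider such a swap $(c,c')\to(c',c)$, and use induction on $c+c'$. Compose the projection to the single part $c+c'$ with the inclusion into $(c',c)$. The result is a sum, with unit coefficients, of the maps \eqref{factor} for all $2\times2$ matrices with these margins. The antidiagonal matrix gives the required swap. Every other matrix involves only a smaller swap.
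\end{proof}

Put $P=\bigoplus_{\bi\in I^r}\sO[[X_1-[i_1],\dots,X_r-[i_r]]]$. The operators
\begin{equation}\label{T}
T_k=\bq+\theta(X_k,X_{k+1})\partial_k
\end{equation}
and the multiplications by $P$ generate the completed affine Hecke algebra $\widehat\sH$ in its polynomial representation. It has the basis $\{T_w\}$ over $P$ on either side, and $X_{k+1}=\bq^{-1}(T_kX_kT_k+T_k)$. There is a surjection $\widehat\sH\to\sH$ that is the identity on $\sH$ and sends $X_1$ to $0$. It sends $X_k$ to the Jucys--Murphy element $L_k$. On the seminormal vector of a standard tableau, $L_k$ acts by $[c]$, where $c$ is the content of the node containing $k$.

Let $P_\alpha=P^{\fS_\alpha}$. Then $P_\alpha=\bigoplus_\bd P_\bd$, summed over the $\alpha$-types. Here $P_\bd$ is the ring of power series in $d^u_i$ variables centred at $[i]$, for all $u$ and $i$, that are symmetric in each of these sets of variables. Let $\epsilon_\bd\in P$ be the identity element of $P_\bd$.

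Let $\beta$ refine $\alpha$. Let $\Omega$ be the set of pairs $k<l$ that lie in the same part of $\alpha$ but in different parts of $\beta$. Write $\Omega=\Omega_0\sqcup\Omega_1$ according to whether that part of $\alpha$ is even or odd. Define $M^\beta_\alpha:P_\beta\to P_\alpha$ and $\Sigma^\alpha_\beta:P_\alpha\to P_\beta$ by
$$
M^\beta_\alpha f=\sum_{w\in\fS_\alpha/\fS_\beta}w\left(f\,\frac{\prod_{\Omega_0}\theta(X_l,X_k)}{\prod_\Omega(X_k-X_l)}\right),
\qquad
\Sigma^\alpha_\beta f=f\prod_{\Omega_1}\theta(X_k,X_l).
$$
Both families are transitive under refinement. Put $\widehat T_\alpha=M^\omega_\alpha\widehat\sH\subseteq\Hom_\sO(P,P_\alpha)$.

\begin{Lemma}\label{Tmod}
There are isomorphisms $\widehat T_\alpha\otimes_{\widehat\sH}\sH\cong z_\alpha\sH$. Under them, composition with $M^\beta_\alpha$ is a unit multiple of the projection, composition with $\Sigma^\alpha_\beta$ is the inclusion, and $f\in P_\alpha$ acts as left multiplication by $f(L_1,\dots,L_r)$.
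\end{Lemma}

\begin{proof}
We first show that $z_\alpha$ is a unit of $\sO$ times $\Sigma^\alpha_\omega M^\omega_\alpha$. It suffices to treat one part. Expand operators as sums of permutations with rational coefficients. By \eqref{T}, the only $T_w$ that involves $w_0$ is
$$
T_{w_0}=\prod_{k<l}\frac{\theta(X_k,X_l)}{X_l-X_k}\circ w_0+\text{lower terms}.
$$
For an even part, $z_\alpha$ is left divisible by each $T_k+1=\partial_k\circ\theta(X_{k+1},X_k)$, so $s_kz_\alpha=z_\alpha$. For an odd part, $z_\alpha$ is right divisible by each $T_k-\bq$, so $z_\alpha s_k=-z_\alpha$. In either case $z_\alpha$ is determined by its coefficient of $w_0$, and comparing these coefficients proves the assertion.

The map $\Sigma^\alpha_\omega$ is injective, so it identifies $\widehat T_\alpha$ with $z_\alpha\widehat\sH=z_\alpha\sH\otimes_\sH\widehat\sH$. Now apply $-\otimes_{\widehat\sH}\sH$. The remaining statements follow from transitivity and from the fact that $P_\alpha$ commutes with $\Sigma^\alpha_\omega$.
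\end{proof}

\section{From KLR algebras to quantum Schur superalgebras}

Let $\bj$ be a word of balanced content. A {\it matching} of $\bj$ pairs the strands of colour $a$ bijectively with those of colour $0$, and the strands of colour $b$ bijectively with those of colour $1$. We require each $a$ or $b$ to lie to the right of its partner. Restricting a function to a matching means identifying the variables of partners. Let $\overline\Pol_\bj$ be the quotient of $\Pol_\bj$ by the functions that vanish on all matchings.

\begin{Lemma}\label{quot}
The action of $R$ descends to $\overline\Pol=\bigoplus_\bj\overline\Pol_\bj$. Bad words act as zero, and $g_\bd\overline\Pol\cong P_\bd$ for every type $\bd$.
\end{Lemma}

\begin{proof}
Let $f\in\Pol_\bj$ vanish on all matchings. If $j_k=j_{k+1}$, then $s_k$ permutes the matchings, and $X_k-X_{k+1}$ is nonzero on each of them. So $\partial_kf$ vanishes on all matchings. If $j_k\ne j_{k+1}$, a matching of $s_k\bj$ either comes from a matching of $\bj$ or pairs the strands $k$ and $k+1$. In the second case the factor $p_{0a}$ or $p_{1b}$ of $\psi_kf$ vanishes on it. This proves the first assertion.

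A bad word has no matchings. A matching of $\bj(\bd)$ stays within the blocks, since each block is balanced. A function symmetric in the runs therefore has the same restriction to all matchings, and these restrictions form $P_\bd$.
\end{proof}

For signed compositions $\alpha,\beta$ of $r$, put
$$
R(\alpha,\beta)=\bigoplus_{\bd,\bd'}g_\bd Rg_{\bd'},
$$
where $\bd$ runs over the $\alpha$-types and $\bd'$ over the $\beta$-types. These spaces are multiplied as matrices. The lemma gives maps
$$
\rho:R(\alpha,\beta)\longrightarrow\Hom_\sO(P_\beta,P_\alpha)
$$
that respect multiplication. The image of $R(\alpha,\alpha)$ contains all multiplications by $P_\alpha$.

\begin{Lemma}\label{merge}
If $\beta$ refines $\alpha$, then $M^\beta_\alpha$ and $\Sigma^\alpha_\beta$ lie in the image of $\rho$.
\end{Lemma}

\begin{proof}
Let $\bd'$ be a $\beta$-type and $\bd$ the $\alpha$-type that it refines. Call the blocks of $\bj(\bd')$ sub-blocks. Let $w$ be the shortest permutation taking $\bj(\bd')$ to $\bj(\bd)$. It crosses a strand of colour $i$ with a strand of colour $j$ in an earlier sub-block of the same block exactly when $i$ precedes $j$ in the word \eqref{words} of that block. Up to renaming variables, $\psi_w$ multiplies by the product $\Pi$ of the corresponding $p_{ij}$. The factors of $\Pi$ are of two kinds.
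\begin{itemize}
\item[(i)] The difference of the two variables, for each $a$ in an earlier sub-block than a $0$, and for each $b$ in an earlier sub-block than a $1$.
\item[(ii)] In even blocks only, a factor $\theta$ for each edge $i\to j$ of the quiver other than $0\to a$ and $b\to1$, and each pair of strands of colours $i,j$ with $j$ in the earlier sub-block.
\end{itemize}
Follow $\psi_w$ by the product of divided differences that symmetrizes from the runs of $\bd'$ to those of $\bd$. We obtain an element $\widetilde M$ of $R$ that acts on $g_{\bd'}\Pol$ by
$$
f\longmapsto\sum_u u(f\,\Pi/\Delta).
$$
Here $u$ runs over the ways of distributing the variables of each colour among the sub-blocks. The denominator $\Delta$ is the product of the differences $X_k-X_l$ of equally coloured variables in different sub-blocks of one block.

Now restrict to a matching. If $u$ separates two partners, then it puts some $a$ or $b$ in an earlier sub-block than its partner, and the term vanishes by (i). In the remaining terms the factors (i) cancel the factors of $\Delta$ of colours $a$ and $b$. The factors (ii) become the non-units among the $\theta(X_l,X_k)$ with $(k,l)\in\Omega_0$. So $\widetilde M$ acts on $P_{\bd'}$ by the formula for $M^\beta_\alpha$ with all unit factors omitted. The product of the omitted factors is a unit of $P_{\bd'}$. Hence $M^\beta_\alpha$ lies in the image of $\rho$.

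The element $\psi_{w^{-1}}$ crosses the same strands in the opposite direction, so it multiplies by the product of the $p_{ji}$. In even blocks this product is $1$. In odd blocks it restricts to the product of the non-units among the $\theta(X_k,X_l)$ with $(k,l)\in\Omega_1$. This is $\Sigma^\alpha_\beta$ up to a unit of $P_{\bd'}$.
\end{proof}

\begin{Prop}\label{Mackey}
For every signed composition $\alpha$ we have $\rho(R(\alpha,\omega))=\widehat T_\alpha$. In particular $\rho(R(\omega,\omega))=\widehat\sH$.
\end{Prop}

\begin{proof}
The operator $T_k+1$ is $\Sigma M$ for an even part of size $2$. So Lemma~\ref{merge} gives the inclusion $\supseteq$.

Conversely, let $\bi$ be a concatenation of $r$ letters and let $\bd$ be an $\alpha$-type. By (R1), $g_\bd R1_\bi$ is spanned by elements
$$
g_\bd\,\psi_{u}\psi_{u'}\psi_w f1_\bi,\qquad f\in\Pol_\bi .
$$
Here $w$ distributes the strands among the blocks of $\bj(\bd)$ and keeps their order within each block. The permutation $u'$ is the shortest one that sorts the colours within each block, and $u$ permutes the strands within runs. We are free to choose the reduced expression of $w$.

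Suppose that $w$ sends the two strands of some letter to different blocks. Take the leftmost such letter, and let $c$ be the smaller of its two block numbers. Let $\mathcal X$ be the set of strands up to and including this letter, and let $\mathcal Y$ be the set of strands sent to the first $c$ blocks. Both sets have balanced content. Their intersection consists of whole letters and one further strand. If that strand has colour $a$ or $b$, then $\mathcal X\cap\mathcal Y$ has bad content. Otherwise $\mathcal X\cup\mathcal Y$ has bad content. Some reduced expression of $w$ begins by arranging the strands in the order
$$
\mathcal X\cap\mathcal Y,\quad \mathcal X\setminus\mathcal Y,\quad \mathcal Y\setminus\mathcal X,\quad\text{the rest},
$$
because this uses only inversions of $w$. With this choice $\psi_w$ passes through a bad word, so it acts as zero on $\overline\Pol$.

Otherwise $w$ permutes whole letters, and we take $\psi_w$ to be a product of swaps of adjacent letters. A swap of two different letters acts as a unit times
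$$
\theta(X_k,X_{k+1})s_k=\theta(X_k,X_{k+1})-(X_k-X_{k+1})(T_k-\bq).
$$
A swap of two equal letters acts as $\pm\partial_k$, by the computation in Lemma~\ref{merge} for an even part of size $2$. On the component in question $\theta(X_k,X_{k+1})$ is a unit, so $\partial_k$ is a unit times $T_k-\bq$ there. Hence $\psi_wf$ acts by an element of $\widehat\sH$.

Finally $g_\bd\psi_u=\partial_{w_0}\circ f'$ for some power series $f'$, and $f'$ can be moved to the right of $\psi_{u'}$. The element $\partial_{w_0}\psi_{u'}$ is, up to sign, the element $\widetilde M$ of Lemma~\ref{merge} for $\beta=\omega$. So $g_\bd\psi_u\psi_{u'}$ acts by an element of $M^\omega_\alpha P$.
\end{proof}

\begin{thm}\label{surj}
For all $m,n,r$ there is a surjective algebra homomorphism
$$
\Phi:\bigoplus_{\alpha,\beta\in\Lambda(m|n,r)}R(\alpha,\beta)\longrightarrow\sS_\sO(m|n,r).
$$
It annihilates $g_\bd R1_\bj Rg_{\bd'}$ for every bad word $\bj$. For an $\alpha$-type $\bd$, the element $\Phi(g_\bd)$ is left multiplication by $\epsilon_\bd(L_1,\dots,L_r)$ on $z_\alpha\sH$.
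\end{thm}

\begin{proof}
Let $\alpha,\beta$ be arbitrary signed compositions and $x\in R(\alpha,\beta)$. By Proposition~\ref{Mackey}, composition with $\rho(x)$ is a homomorphism $\widehat T_\beta\to\widehat T_\alpha$ of right $\widehat\sH$-modules. Let $\Phi(x):z_\beta\sH\to z_\alpha\sH$ be the map that it induces by Lemma~\ref{Tmod}. Then $\Phi$ respects multiplication. Its image contains all inclusions and projections by Lemma~\ref{merge}, and hence all $\phi_A$ by Lemma~\ref{generate}. The last two assertions follow from Lemmas~\ref{quot} and~\ref{Tmod}.
\end{proof}

\begin{Cor}\label{lift}
For each irreducible $\sS_F(m|n,r)$-module $D$ there is an irreducible admissible $R$-module $\widetilde D$ with $\dim g_\bd\widetilde D=\dim\Phi(g_\bd)D$ for all $\alpha$-types $\bd$ with $\alpha\in\Lambda(m|n,r)$. The module $\widetilde D$ determines $D$.
\end{Cor}

\begin{proof}
The source of $\Phi$ is the opposite endomorphism algebra of the projective module $\bigoplus_\bd Rg_\bd$. Its irreducible modules are therefore the nonzero spaces $\bigoplus_\bd g_\bd\widetilde D$ with $\widetilde D$ irreducible. Let $\widetilde D$ correspond to $D$. If $1_\bj\widetilde D\ne0$, then irreducibility gives $g_\bd R1_\bj Rg_{\bd'}\widetilde D\ne0$ for some $\bd,\bd'$. So $\bj$ is not bad.
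\end{proof}

\section{Super-cell modules and irreducible characters}

Let $\nu$ be a partition of $r$ with $\nu_{m+1}\le n$. Let $L(\nu)_F$ be the specialization of a free integral form of the super-cell module, for instance the form in \cite[Rem.~7.9]{DR}. Its basis is indexed by semistandard supertableaux, so its character is $\hs_\nu(\xi/\eta)$. Put $L(\nu)_F=0$ if $\nu_{m+1}>n$.

The algebra $\sH_K$ is split semisimple. Let $V^\nu$ be its irreducible module with a seminormal basis indexed by the standard $\nu$-tableaux. The irreducible $\sS_K$-modules are the nonzero spaces $\bigoplus_\alpha z_\alpha V^\nu$, and their characters $\hs_\nu$ are linearly independent \cite{BR}. Hence $L(\nu)_F$ is the reduction modulo $t$ of an $\sO$-lattice in $\bigoplus_\alpha z_\alpha V^\nu$. Its composition factors do not depend on the lattice. Every irreducible $\sS_F$-module occurs in some $L(\nu)_F$, since $\sS_\sO$ is a lattice in $\sS_K$.

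\begin{Lemma}\label{compare}
For $\alpha\in\Lambda(m|n,r)$ and every $\alpha$-type $\bd$,
$$
\dim\Phi(g_\bd)L(\nu)_F=\dim g_\bd(S^{\kappa(\nu,\emptyset)})^\flat .
$$
\end{Lemma}

\begin{proof}
The left side is $\dim_K\epsilon_\bd(L_1,\dots,L_r)z_\alpha V^\nu$. Decompose $V^\nu$ according to the chain of shapes occupied by the first $\alpha_1,\alpha_1+\alpha_2,\dots$ entries. Each summand is an outer tensor product of skew representations. The idempotent acts on it as $1$ if the skew shapes have residue contents $d^1,d^2,\dots$, and as $0$ otherwise. By Pieri's rules, $z_\alpha$ has rank one on the summand if the even steps are horizontal strips and the odd steps are vertical strips, and rank zero otherwise. The resulting count is that of Proposition~\ref{chains} for $\mu=\emptyset$.
\end{proof}

\begin{Lemma}\label{Frob}
Let $\mu$ be a partition and $N\ge e|\mu|$. There is an irreducible $\sS_F(N|N,e|\mu|)$-module with character $f_\mu(\eta_1^e,\dots,\eta_N^e)$, where $f_\mu$ is a symmetric polynomial with leading monomial $\eta^\mu$. The same holds with $\xi$ in place of $\eta$.
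\end{Lemma}

\begin{proof}
The weights with zero even part cut out a $q$-Schur algebra. This algebra has an irreducible module with a character of the stated form, namely a Frobenius twist \cite[\S3.2]{D1}. Let $D$ be the corresponding irreducible $\sS_F$-module.

Suppose $D$ has a weight $\beta$ with nonzero even part. By irreducibility, some $\phi_A$ maps the $\beta$-weight space nontrivially to a weight space with zero even part. The even rows of $A$ vanish and some even column does not. So the list $\alpha'$ in \eqref{factor} can be regarded as a weight with zero even part, and it has an entry equal to $1$. This is not a weight of $D$, because $e\geq2$. Since $\phi_A$ factors through it, we have a contradiction. The proof for $\xi$ is the same with the parities interchanged.
\end{proof}

By Lemma~\ref{block}, the matrix $(d_{\kappa(\la,\mu),\kappa(\sigma,\tau)})$ with rows and columns indexed by $\Pi_r$ is unitriangular. Define polynomials $\chi_{\sigma,\tau}$ in $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_n$ by the equations
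\begin{equation}\label{system}
\hs_\la(\xi/\eta)\,s_\mu(\eta_1^e,\dots,\eta_n^e)=\sum_{(\sigma,\tau)\in\Pi_r}d_{\kappa(\la,\mu),\kappa(\sigma,\tau)}\,\chi_{\sigma,\tau}
\qquad((\la,\mu)\in\Pi_r).
\end{equation}

\begin{thm}\label{main}
Let $F$ be any field, let $q$ have quantum characteristic $e$, and let $m,n,r$ be arbitrary.
\begin{itemize}
\item[(1)] For each $(\la,\mu)\in\Pi_r$ with $\chi_{\la,\mu}\ne0$ there is an irreducible $\sS_F(m|n,r)$-module $D(\la,\mu)$ with character $\chi_{\la,\mu}$. These modules form a complete set of pairwise non-isomorphic irreducible modules.
\item[(2)] For these pairs and every partition $\nu$ of $r$,
$$
[L(\nu)_F:D(\la,\mu)]=d_{\kappa(\nu,\emptyset),\kappa(\la,\mu)} .
$$
\item[(3)] If $m,n\ge r$, then every $\chi_{\la,\mu}$ is nonzero, and $D(\la,\mu)$ has highest weight $\la|e\mu$.
\end{itemize}
\end{thm}

\begin{proof}
By \eqref{stand}, Lemma~\ref{block} and the exactness of $\flat$,
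\begin{equation}\label{chi}
\chi_{\la,\mu}=\ch_{m|n}(D^{\kappa(\la,\mu)})^\flat .
\end{equation}
In particular its coefficients are nonnegative.

Assume first that $m=n=N\ge r$. The module $(S^{\kappa(\nu,\emptyset)})^\flat$ is admissible by Proposition~\ref{chains}, and so are the modules $\widetilde D$ of Corollary~\ref{lift}. Lemma~\ref{compare} and Proposition~\ref{separate} therefore give, in the Grothendieck group of $R$,
\begin{equation}\label{identity}
\sum_D[L(\nu)_F:D]\,[\widetilde D]=\big[(S^{\kappa(\nu,\emptyset)})^\flat\big]
=\sum_{(\la,\mu)\in\Pi_r}d_{\kappa(\nu,\emptyset),\kappa(\la,\mu)}\big[(D^{\kappa(\la,\mu)})^\flat\big].
\end{equation}
Every $D$ occurs on the left for some $\nu$. By Lemma~\ref{flat}(2), $\widetilde D\cong(D^{\kappa(\la,\mu)})^\flat$ for a unique $(\la,\mu)\in\Pi_r$. This defines an injection from the set of irreducible modules into $\Pi_r$.

To see that it is bijective, identify $\bigoplus_\alpha z_\alpha\sH$ with the $r$th tensor power of the natural superspace \cite[Prop.~8.3]{DR}. Restriction to a parabolic Hecke subalgebra gives a homomorphism
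$$
\sS_\sO(N|N,r_1+r_2)\longrightarrow\sS_\sO(N|N,r_1)\otimes\sS_\sO(N|N,r_2).
$$
So we can form tensor products of modules, and characters multiply. For $(\la,\mu)\in\Pi_r$, tensor $L(\la)_F$ with the module of Lemma~\ref{Frob}. The character of the product has leading monomial $\xi^\la\eta^{e\mu}$, and so does the character of one of its composition factors. Hence there are at least $|\Pi_r|$ irreducible modules, and the injection is a bijection. Now (1) follows from \eqref{chi}, and (2) follows from \eqref{identity}.

The left side of \eqref{system} has leading monomial $\xi^\la\eta^{e\mu}$. Assume by induction that $\chi_{\sigma,\tau}$ has leading monomial $\xi^\sigma\eta^{e\tau}$ whenever $\kappa(\sigma,\tau)\triangleleft\kappa(\la,\mu)$. If such a $\chi_{\sigma,\tau}$ occurs on the right side, then $\xi^\sigma\eta^{e\tau}$ is strictly smaller than $\xi^\la\eta^{e\mu}$, because all coefficients are nonnegative. So $\xi^\la\eta^{e\mu}$ is the leading monomial of $\chi_{\la,\mu}$. This proves (3).

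For general $m,n$, choose $N\ge m,n,r$. Then $\sS_F(m|n,r)=\epsilon\,\sS_F(N|N,r)\,\epsilon$, where $\epsilon$ is the sum of the weight idempotents for $\Lambda(m|n,r)$. The irreducible modules of this algebra are the nonzero spaces $\epsilon D(\la,\mu)$. The functor $M\mapsto\epsilon M$ is exact. It sets the superfluous variables in a character equal to zero, and it takes a lattice for the super-cell module of $\nu$ to another such lattice. All three assertions follow.
\end{proof}

\begin{Cor}\label{KLcor}
The decomposition numbers of the super-cell modules and the irreducible characters depend only on $e$ and $\operatorname{char}F$.
\begin{itemize}
\item[(1)] If $\operatorname{char}F$ does not divide $e+2$, the numbers $d_{\kappa,\kappa'}$ in Theorem~\ref{main} are decomposition numbers of a Hecke algebra of type $A$ at a primitive $(e+2)$th root of unity in $\overline F$.
\item[(2)] If $\operatorname{char}F=0$, then $d_{\kappa,\kappa'}$ is the value at $1$ of the coefficient of $\kappa^t$ in the canonical basis vector $G((\kappa')^t)$ of the basic representation of quantum $\widehat{\mathfrak{sl}}_{e+2}$. This coefficient is a parabolic Kazhdan--Lusztig polynomial of affine type $A$.
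\end{itemize}
\end{Cor}

\begin{proof}
The cyclotomic KLR algebra is defined and cellular over the prime field. Part (1) is the isomorphism theorem of \cite{BK}, together with \cite{HM}. Part (2) is then Ariki's theorem \cite{Ar,LLT}, combined with \cite{GW,VV}.
\end{proof}

\begin{example}
If $r<e$, all the partitions $\kappa(\nu,\emptyset)$ are cores. The matrix in \eqref{system} is then the identity, and the super-cell modules are irreducible, as in the generic case.

If $r=e$, the pair $(\emptyset,(1))$ and the pairs $((e-i,1^i),\emptyset)$ give the $e+1$ restricted partitions in one block of weight one. They are totally ordered, with $\kappa(\emptyset,(1))$ the smallest. Each Specht module has its own irreducible module and the preceding one, if there is one, as composition factors. Thus $\chi_{\emptyset,(1)}=\sum_j\eta_j^e$ and
$$
\chi_{(e-i,1^i),\emptyset}=\sum_{c=i}^{e-1}(-1)^{c-i}\hs_{(e-c,1^c)}(\xi/\eta)+(-1)^{e-i}\sum_j\eta_j^e .
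$$
For $m=n=1$ we obtain the $e+1$ characters $\xi^{e-i}\eta^i$, $0\le i\le e$, although there are only $e$ super-cells.
\end{example}

\section{Relation with general linear supergroups}

Assume now that $\operatorname{char}F\ne2$ and $m,n\ge1$. If $q\ne1$, we consider finite dimensional weight supermodules for Lusztig's form of quantum $\mathfrak{gl}(m|n)$ specialized at $v$. If $v=1$ and $F$ is algebraically closed, we consider finite dimensional supermodules for $GL(m|n)$.

In both cases the irreducible supermodules $E(\pi)$ are classified, up to parity, by their highest weights. These are the $\pi\in\mathbb Z^{m+n}$ with $\pi_1\ge\dots\ge\pi_m$ and $\pi_{m+1}\ge\dots\ge\pi_{m+n}$. The $\sS_F(m|n,r)$-supermodules form the full subcategory of polynomial supermodules of degree $r$. See \cite[\S\S3--5]{DLZ} and \cite[\S\S4--5]{BKu}. Theorem~\ref{main} also determines the characters of the non-polynomial supermodules.

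\begin{thm}\label{group}
Let $\pi$ be a highest weight as above. Choose $c\ge0$ such that all entries of $\pi^+=\pi+ec(1,\dots,1)$ are at least $n$, and let $r$ be their sum. Then exactly one $\chi_{\la,\mu}$ with $(\la,\mu)\in\Pi_r$ has a leading monomial of exponent $\pi^+$, and
$$
\ch E(\pi)=(\xi_1\cdots\xi_m\,\eta_1\cdots\eta_n)^{-ec}\,\chi_{\la,\mu}.
$$
\end{thm}

\begin{proof}
Let $\nu$ be the partition whose first $m$ rows have lengths $\pi_1^+,\dots,\pi_m^+$, and whose columns below row $m$ have lengths $\pi^+_{m+1},\dots,\pi^+_{m+n}$. The leading monomial of $\hs_\nu$ has exponent $\pi^+$. So $E(\pi^+)$ is a composition factor of $L(\nu)_F$, and it is isomorphic to a unique $D(\la,\mu)$.

Apply Lemma~\ref{Frob} to the partitions $(1^m)$ and $(1^n)$, and truncate to $\Lambda(m|n,em)$ and $\Lambda(m|n,en)$. This gives one dimensional modules with characters $(\xi_1\cdots\xi_m)^e$ and $(\eta_1\cdots\eta_n)^e$. Tensoring $E(\pi)$ with $c$ copies of each gives an irreducible supermodule of highest weight $\pi^+$.
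\end{proof}

\begin{rem}
(1) At a complex root of unity, Theorem~\ref{group} and Corollary~\ref{KLcor}(2) express every irreducible character in terms of Kazhdan--Lusztig polynomials. There is no condition on the highest weight or on the size of $e$.

(2) For $GL(m|n)$ in characteristic $p>2$ we have $e=p$, and $p$ does not divide $p+2$. The irreducible characters are therefore determined by the decomposition numbers of Hecke algebras of type $A$ at a primitive $(p+2)$th root of unity in characteristic $p$. By \cite[2.3(7)]{D2}, the signed $p$-Kostka numbers are weight multiplicities of irreducible modules. So they are all given by \eqref{system}, including the projective ones that remain in the reduction of \cite{GL}.
\end{rem}

\begin{thebibliography}{DGW}

\bibitem[Ar]{Ar} S. Ariki, {\it On the decomposition numbers of the Hecke algebra of $G(m,1,n)$}, J. Math. Kyoto Univ. {\bf 36} (1996), 789--808.

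\bibitem[BR]{BR} A. Berele and A. Regev, {\it Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}, Adv. Math. {\bf 64} (1987), 118--175.

\bibitem[BK]{BK} J. Brundan and A. Kleshchev, {\it Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras}, Invent. Math. {\bf 178} (2009), 451--484.

\bibitem[BKu]{BKu} J. Brundan and J. Kujawa, {\it A new proof of the Mullineux conjecture}, J. Algebraic Combin. {\bf 18} (2003), 13--39.

\bibitem[CM]{CM} J. Chuang and H. Miyachi, {\it Runner removal Morita equivalences}, in: Representation theory of algebraic groups and quantum groups, Progr. Math. {\bf 284}, Birkh\"auser, 2010.

\bibitem[D1]{D1} S. Donkin, {\it The $q$-Schur algebra}, London Math. Soc. Lecture Note Ser. {\bf 253}, Cambridge Univ. Press, 1998.

\bibitem[D2]{D2} S. Donkin, {\it Symmetric and exterior powers, linear source modules and representations of Schur superalgebras}, Proc. London Math. Soc. {\bf 83} (2001), 647--680.

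\bibitem[DGW]{DGW} J. Du, H. Gu and J. Wang, {\it Irreducible representations of $q$-Schur superalgebras at a root of unity}, arXiv:1301.0161.

\bibitem[DLZ]{DLZ} J. Du, Y. Lin and Z. Zhou, {\it Polynomial super representations of $U_q^{\rm res}(\mathfrak{gl}_{m|n})$ at roots of unity}, arXiv:1804.02126.

\bibitem[DR]{DR} J. Du and H. Rui, {\it Quantum Schur superalgebras and Kazhdan--Lusztig combinatorics}, J. Pure Appl. Algebra {\bf 215} (2011), 2715--2737; arXiv:1010.3800.

\bibitem[EM]{EM} A. Evseev and A. Mathas, {\it Content systems and deformations of cyclotomic KLR algebras of type $A$ and $C$}, arXiv:2209.00134.

\bibitem[F]{F} M. Fayers, {\it Another runner removal theorem for $v$-decomposition numbers of Iwahori--Hecke algebras and $q$-Schur algebras}, J. Algebra {\bf 310} (2007), 396--404.

\bibitem[GL]{GL} E. Giannelli and K. J. Lim, {\it On signed $p$-Kostka matrices}, arXiv:2003.10900.

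\bibitem[GW]{GW} F. Goodman and H. Wenzl, {\it Crystal bases of quantum affine algebras and affine Kazhdan--Lusztig polynomials}, Internat. Math. Res. Notices (1999), 251--275.

\bibitem[HKN]{HKN} D. Hemmer, J. Kujawa and D. Nakano, {\it Representation type of Schur superalgebras}, arXiv:math/0411390.

\bibitem[HM]{HM} J. Hu and A. Mathas, {\it Graded cellular bases for the cyclotomic Khovanov--Lauda--Rouquier algebras of type $A$}, Adv. Math. {\bf 225} (2010), 598--642.

\bibitem[JM]{JM} G. James and A. Mathas, {\it Equating decomposition numbers for different primes}, J. Algebra {\bf 258} (2002), 599--614.

\bibitem[KL]{KL} M. Khovanov and A. Lauda, {\it A diagrammatic approach to categorification of quantum groups I}, Represent. Theory {\bf 13} (2009), 309--347.

\bibitem[LLT]{LLT} A. Lascoux, B. Leclerc and J.-Y. Thibon, {\it Hecke algebras at roots of unity and crystal bases of quantum affine algebras}, Comm. Math. Phys. {\bf 181} (1996), 205--263.

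\bibitem[Ma]{Ma} R. Maksimau, {\it Categorical representations and KLR algebras}, Algebra Number Theory {\bf 12} (2018), 1887--1921.

\bibitem[MZ]{MZ} F. Marko and A. Zubkov, {\it Schur superalgebras in characteristic $p$, II}, Bull. London Math. Soc. {\bf 38} (2006), 99--112.

\bibitem[MS]{MS} V. Miemietz and C. Stroppel, {\it Affine quiver Schur algebras and $p$-adic $GL_n$}, Selecta Math. {\bf 25} (2019).

\bibitem[Q]{Q} T. Qin, {\it Subdivision and runner removal theorems}, arXiv:2602.22494.

\bibitem[Ro]{Ro} R. Rouquier, {\it $2$-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem[SW]{SW} C. Stroppel and B. Webster, {\it Quiver Schur algebras and $q$-Fock space}, arXiv:1110.1115.

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, {\it On the decomposition matrices of the quantized Schur algebra}, Duke Math. J. {\bf 100} (1999), 267--297.

\end{thebibliography}

\end{document}
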